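\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\symgp{{\mathfrak S}}
\def\brgp{{\mathfrak B}}
\def\cT{{\cal T}}
\def\cO{{\cal O}}
\def\cE{{\cal E}}
\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\Aut{\mathop{\rm Aut}\nolimits}
\def\Var{\mathop{\rm Var}\nolimits}
\def\proof{\noindent{\bf Proof:\quad}}
\def\qed{\hfill{\large $\Box$}\medskip}

\title{\bf Approximate enumeration of ramified coverings of the sphere, and a spectral gap for Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the number of connected coverings of the sphere with two arbitrary branch points and $r$ simple ones can be approximated within a factor $1\pm\varepsilon$ in randomized time polynomial in $r$, $1/\varepsilon$ and the logarithm of the degree. The genus and the two ramification types are unrestricted. We also show that random Hurwitz moves mix in polynomial time on every orbit, provided that all but two of the branch points involve a bounded number of sheets. Both results come from an inequality, with best possible constant $1-\cos(\pi/r)$, that holds for every transitive action of the annular braid group on a finite set. It is proved by applying the Hodge index theorem to coverings of the del Pezzo surface of degree six.
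\end{abstract}

\section{Introduction}

\subsection{Background and new results}

Let $\alpha$ and $\beta$ be partitions of $n$, with $l(\alpha)$ and $l(\beta)$ parts. Consider the meromorphic functions of degree $n$ on compact connected surfaces of genus $g$ whose zeros have orders $\alpha_1,\alpha_2,\ldots,$ whose poles have orders $\beta_1,\beta_2,\ldots,$ and whose remaining critical values are simple. There are
\begin{equation}\label{er}
r=l(\alpha)+l(\beta)+2g-2
\end{equation}
of these remaining values. When they are fixed, the number of such coverings of the sphere, each weighted by the reciprocal of its number of automorphisms, is the {\em double Hurwitz number} $H_g(\alpha,\beta)=H_g(\beta,\alpha)$.

Hurwitz~\cite{H} evaluated $H_0(1^n,\beta)$. Goulden, Jackson and Vainshtein~\cite{GJV} sought similar expressions in higher genus, because the general answer in terms of characters is too unwieldy to use. They conjectured a formula for $H_1(1^n,\beta)$, which was proved in~\cite{GJ,V}, and a polynomial form for $H_g(1^n,\beta)$, which follows from the formula of Ekedahl, Lando, Shapiro and Vainshtein~\cite{ELSV}.

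For general $\alpha$ and $\beta$ much is known about the structure of the numbers. Their generating series satisfies the Toda equations~\cite{O}. They are piecewise polynomial in the parts~\cite{GJVa}, with a wall wherever a subsum of $\alpha$ equals a subsum of $\beta$ (see~\cite{SSV,J}). They are also weighted sums over trivalent graphs~\cite{CJM}. When one partition has a single part, Goulden, Jackson and Vakil~\cite[Theorem~3.1]{GJVa} showed that
\begin{equation}\label{eone}
H_g(\alpha,(n))=\frac{r!\,n^{r-1}}{|\Aut\alpha|}\,[x^{2g}]\;
\frac{x/2}{\sinh(x/2)}\prod_{j=1}^{l(\alpha)}\frac{\sinh(\alpha_jx/2)}{\alpha_jx/2},
\end{equation}
where $\Aut\alpha$ is the group of permutations of equal parts of $\alpha$.

These results do not give an efficient way of finding even the approximate size of $H_g(\alpha,\beta)$ when both partitions have many parts. The general formulas have more than polynomially many terms, often of both signs. Asymptotic results concern particular ranges of the parameters; for high genus see Chapuy, Louf and Walsh~\cite{CLW} and Louf and Teyssier~\cite{LT}. Duchi, Poulalhon and Schaeffer~\cite{DPS} gave an efficient method for generating random simple coverings of genus zero.

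Our first result solves the approximate form of the enumeration problem for all $g$, $\alpha$ and $\beta$.

\begin{theorem}\label{T1}
There is a randomized algorithm that, given $g$, $\alpha$, $\beta$ and $0<\varepsilon<1$, returns with probability at least $3/4$ a number between $(1-\varepsilon)H_g(\alpha,\beta)$ and $(1+\varepsilon)H_g(\alpha,\beta)$. Its running time is polynomial in $g$, $l(\alpha)$, $l(\beta)$, $\log n$ and $1/\varepsilon$.
\end{theorem}

The dependence on $\log n$ means that the parts may be given in binary. The algorithm is therefore efficient even when a single permutation of the sheets is too long to write out.

Next we consider how coverings are transformed into each other. A covering with critical values $0$, $\infty$ and $r$ others is encoded by a tuple $(\sigma;t_1,\ldots,t_r)$ of permutations in $\symgp_n$. Put $t_0=\sigma$. For $0\le i<r$, the {\em Hurwitz move} $s_i$ makes the replacement
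$$(t_i,t_{i+1})\longmapsto(t_it_{i+1}t_i^{-1},\,t_i).$$
These moves define an action of the braid group on strands $0,1,\ldots,r$. The braids in which strand $0$ returns to its place form the {\em annular braid group} $\brgp_r$, which is generated by $s_0^2,s_1,\ldots,s_{r-1}$. The {\em Hurwitz walk} does nothing with probability $1/2$, and otherwise applies one of these $r$ generators or its inverse, chosen uniformly.

When the $t_i$ are transpositions, the orbits were studied by Clebsch~\cite{C} and Hurwitz~\cite{H} for simple coverings, by Kluitmann~\cite{Kl} for one arbitrary branch point, and by Wajnryb~\cite{W} for two. Adin and Roichman~\cite{AR} studied distances in the orbit of minimal factorizations of an $n$-cycle. We prove that a polynomial number of random moves suffices to equidistribute on any of these orbits, and on many others.

\begin{theorem}\label{T2}
Let $r\ge2$, let $\sigma\in\symgp_n$ be arbitrary, and let each of $t_1,\ldots,t_r\in\symgp_n$ move at most $k$ symbols. The Hurwitz walk on the $\brgp_r$-orbit of $(\sigma;t_1,\ldots,t_r)$ has spectral gap at least $r^{-6}n^{-8k}$. From any starting point, it is within total variation distance $\varepsilon$ of the uniform distribution after $\lceil r^6n^{8k}(kr\log n+\log\varepsilon^{-1})\rceil$ steps.
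\end{theorem}

Both theorems are deduced from an inequality in which the symmetric group plays no part. In $\brgp_r$ let
$$y_1=s_0^2,\qquad y_{i+1}=s_iy_is_i,\qquad K_i=\langle s_i,y_1,\ldots,y_r\rangle\qquad(1\le i<r).$$
If $\brgp_r$ acts on a finite set $X$, let $P_i$ be the operator on $\RR^X$ that averages a function over each orbit of $K_i$. We give $\RR^X$ the inner product $\langle f,h\rangle=\sum_xf(x)h(x)$.

\begin{theorem}\label{T3}
Let $r\ge2$, and let $\brgp_r$ act transitively on a finite set $X$. If $f\in\RR^X$ has sum zero, then
$$\sum_{i=1}^{r-1}\|f-P_if\|^2\ \ge\ \Bigl(1-\cos\frac{\pi}{r}\Bigr)\|f\|^2.$$
The constant is best possible for every $r$.
\end{theorem}

In particular, Theorem~\ref{T3} applies to every component of every Hurwitz space of coverings of the sphere with $r+2$ branch points. The constant does not depend on the degree, the genus, the ramification types or the monodromy group. We shall use it together with the estimate $1-\cos(\pi/r)\ge4/r^2$.

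\subsection{New methods and the organization of the paper}

In~\cite{GJV} the cut-and-join analysis of a factorization leads to a differential equation. Here it supplies the states of a Markov chain, a step of which rearranges two consecutive cuts or joins. The main task is to control the interaction of two overlapping steps, and these involve three branch points. We compactify the space of positions of the three points, and turn a function on coverings into a divisor on a projective surface. The Hodge index theorem then gives the required bound.

Several ingredients come from earlier work. Inequalities of Hodge type were used to prove rapid mixing for bases of matroids by Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV}. The passage from pairs of projections to a spectral gap is the method of Dymara and Januszkiewicz~\cite{DJ}, in the sharp form due to Kassabov~\cite{Ka}. Closest to our use of it is the theorem of Leake, Lindberg and Oveis Gharan~\cite{LLO} that a local eigenvalue bound of $1/2$ implies rapid mixing on path complexes. The compactification is that of Losev and Manin~\cite{LM}, and the reduction of counting to sampling follows Jerrum, Valiant and Vazirani~\cite{JVV}.

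Section~\ref{sfac} describes the action of $\brgp_r$ on factorizations. Section~\ref{sthree} contains the geometric argument. Theorems~\ref{T3} and~\ref{T2} are proved in Sections~\ref{sT3} and~\ref{sT2}. Section~\ref{sprim} identifies a large orbit of factorizations, which is used in Section~\ref{sdiag} to analyze the Markov chain. Theorem~\ref{T1} is proved in Section~\ref{sT1}, and Section~\ref{scom} comments on the limits of the results.

\section{Transitive ordered factorizations and braids}\label{sfac}

Permutations are composed as functions, and the moves in a braid are applied from left to right. The {\em partial products} of $x=(\sigma;t_1,\ldots,t_r)$ are
$$\pi_i=\sigma t_1\cdots t_i\qquad(0\le i\le r).$$
Let $\cT_g(\alpha,\beta)$ be the set of tuples $x$, with $r$ given by~(\ref{er}), such that
\begin{enumerate}
\item $\sigma$ has cycle type $\alpha$, and $\pi_r$ has cycle type $\beta$;
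\item $t_1,\ldots,t_r$ are transpositions;
\item $\sigma,t_1,\ldots,t_r$ generate a transitive subgroup of $\symgp_n$.
\end{enumerate}
By Hurwitz's construction, $H_g(\alpha,\beta)=|\cT_g(\alpha,\beta)|/n!$. The transposition $t_i$ is a {\em cut} if its two symbols lie on one cycle of $\pi_{i-1}$, which it then splits in two. Otherwise it is a {\em join}, and it merges two cycles.

We use the following standard facts about braids. The group $\brgp_r$ is the fundamental group of the space of $r$-element subsets of $\CC^*$. If the base point is $0<z_1<\cdots<z_r$, then $s_i$ interchanges $z_i$ and $z_{i+1}$ by a half twist, and $y_i$ carries $z_i$ once round the circle $|z|=z_i$. The $y_j$ commute with each other, $s_i$ commutes with $y_j$ for $j\ne i,i+1$, and the full rotation $y_1\cdots y_r$ is central. Replacing strand $0$ by $i$ parallel strands gives, for $1\le i\le r-2$, a homomorphism
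\begin{equation}\label{ecable}
\brgp_3\longrightarrow\brgp_r,\qquad(y_1,s_1,s_2)\longmapsto(y_i,s_i,s_{i+1}).
\end{equation}

\begin{lemma}\label{Ly}
Let $c=\pi_{i-1}t_i\pi_{i-1}^{-1}$. The braid $y_i$ conjugates $\sigma,t_1,\ldots,t_{i-1}$ by $c$, and replaces $t_i$ by $c$. The braid $y_1\cdots y_i$ conjugates $\sigma,t_1,\ldots,t_i$ by $\pi_i$. Neither braid changes the later entries.
\end{lemma}
\proof We have $y_i=(s_{i-1}\cdots s_0)(s_0\cdots s_{i-1})$. The first factor turns $(\sigma,t_1,\ldots,t_i)$ into $(c,\sigma,t_1,\ldots,t_{i-1})$. The second returns $c$ to position $i$, and conjugates by $c$ the entries that it passes. The statement about $y_1\cdots y_i$ follows by induction, since $c=\pi_i\pi_{i-1}^{-1}=\pi_it_i\pi_i^{-1}$. \qed

For $1\le i<r$ let $A_i=\langle s_i,y_i\rangle$, a group that also contains $y_{i+1}$. By Lemma~\ref{Ly}, $A_i$ acts on the triple $(\pi_{i-1};t_i,t_{i+1})$ as $\brgp_2$ does. In doing so it conjugates $\sigma,t_1,\ldots,t_{i-1}$ simultaneously, and leaves $\pi_{i+1},t_{i+2},\ldots,t_r$ unchanged.

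Suppose that $\brgp_r$ acts on a finite set $X$. For a subgroup $G$, let $P(G)$ be the orthogonal projection of $\RR^X$ onto the $G$-invariant functions. Two such projections commute if the subgroups commute elementwise, or if one contains the other. Hence
\begin{equation}\label{eP}
P_i=P(A_i)\prod_{j\ne i,i+1}P(\langle y_j\rangle),
\end{equation}
where the factors commute. If $|i-j|\ge2$, then every factor of $P_i$ commutes with every factor of $P_j$, so $P_iP_j=P_jP_i$.

\section{An inequality for three strands}\label{sthree}

We need the Hodge index theorem in the following form. If $\Lambda$ is an ample divisor on a connected normal projective surface, and $\Delta$ is a real linear combination of Cartier divisors with $\Delta\cdot\Lambda=0$, then $\Delta^2\le0$. This follows from the signature of the intersection form on a smooth surface~\cite[V.1.9]{Ha}, by pulling back to a resolution.

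\begin{proposition}\label{Pthree}
Let $\brgp_3$ act transitively on a finite set $X$. Let $f,h\in\RR^X$ have sum zero, with $f$ invariant under $K_1$ and $h$ invariant under $K_2$. Then
$$|\langle f,h\rangle|\le\tfrac12\|f\|\,\|h\|.$$
\end{proposition}
\proof The central element $y_1y_2y_3$ preserves $f$ and $h$, and its orbits all have the same size. Replacing $X$ by the set of these orbits, we may assume that it acts trivially.

\medskip\noindent{\bf The covering.}
Let $U$ be the space of three-element subsets of $\CC^*$. The action on $X$ defines a connected covering $\widetilde U\to U$ with fibre $X$. Let $U_1\subset U$ be the open set on which one point has strictly larger modulus than both others, and let $U_2$ be the open set on which one point has strictly smaller modulus than both others.

Dividing by the outermost point identifies $U_1$ with the product of $\CC^*$ and the space of two-element subsets of the punctured unit disc. So $U_1$ is connected, and its loops generate $\langle y_1y_2y_3,s_1,y_1\rangle=K_1$. In the same way, $U_2$ is connected and its loops generate $\langle y_1y_2y_3,s_2,y_2\rangle=K_2$. It follows that $f$ extends to a locally constant function on the part of $\widetilde U$ over $U_1$, and $h$ to one on the part over $U_2$. The set $U_1\cap U_2$ is connected and contains the base point. Every fibre over it can therefore be identified with $X$ in a way that preserves both $f$ and $h$.

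Pull the covering back to the space of ordered triples. The scaling action of $\CC^*$ lifts, because the full rotation acts trivially on $X$. On dividing by this action we obtain a covering of degree $|X|$ of
$$M=\{(z_1:z_2:z_3)\in\PP^2:\ z_1,z_2,z_3\mbox{ are nonzero and distinct}\}.$$
This covering may be disconnected. However, $\symgp_3$ acts on it by reordering the points, and permutes its components transitively since $\widetilde U$ is connected.

\medskip\noindent{\bf The compactification.}
Let $S\supset M$ be the blow-up of $\PP^2$ at the three coordinate points. Let $E_j$ be the exceptional curve over the $j$-th coordinate point, and let $E'_j$ be the strict transform of the line $z_j=0$. These six curves have self-intersection $-1$ and form a hexagon: $E_j$ meets $E'_l$ transversally in one point when $j\ne l$, and no other two of them meet. Their sum $\Lambda$ is the anticanonical divisor. It is ample and has degree one on each of the six curves.

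The ratios $z_j/z_l$ extend to morphisms $S\to\PP^1$. The condition that $z_j$ have strictly largest modulus therefore defines a connected open neighbourhood $N_j$ of $E_j$. The condition that $z_j$ have strictly smallest modulus defines a connected open neighbourhood $N'_j$ of $E'_j$.

By the Riemann existence theorem and normalization, our covering of $M$ extends to a finite morphism $\varphi\colon\widetilde S\to S$, where $\widetilde S$ is a disjoint union of normal projective surfaces. The action of $\symgp_3$ extends as well. Removing a proper analytic subset does not disconnect a connected normal complex space. Hence $f$ extends to a locally constant function on each $\varphi^{-1}(N_j)$, and $h$ to one on each $\varphi^{-1}(N'_j)$.

\medskip\noindent{\bf The divisor.}
For a connected component $W$ of $\varphi^{-1}(N_j)$, let $d_W$ be its degree over $N_j$, and let $E_W$ be the part of $\varphi^*E_j$ that lies in $W$. Then $E_W$ is a Cartier divisor on $\widetilde S$, and $\varphi_*E_W=d_WE_j$. Distinct divisors $E_W$ are disjoint, so the projection formula gives
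$$E_W^2=E_W\cdot\varphi^*E_j=-d_W,\qquad E_W\cdot\varphi^*\Lambda=d_W.$$
The components $V$ of the sets $\varphi^{-1}(N'_l)$ give divisors $E'_V$ with the same properties.

If $W$ lies over $N_j$ and $V$ over $N'_l$, then $E_W$ and $E'_V$ can meet only over $E_j\cap E'_l$. At a common point, their equations are the pull-backs of two local coordinates on $S$. Their intersection multiplicity there is thus the local degree of $\varphi$. For $j\ne l$ it follows that $E_W\cdot E'_V$ is the number of points of $W\cap V$ in a general fibre near $E_j\cap E'_l$.

Now put
$$\Delta=\sum_Wf(W)E_W+\sum_Vh(V)E'_V,$$
where the sums run over the components above all six neighbourhoods. The hexagon has three sides of each kind and six corners, so
$$\Delta^2=-3\|f\|^2-3\|h\|^2+12\langle f,h\rangle,\qquad
\Delta\cdot\varphi^*\Lambda=3\sum_xf(x)+3\sum_xh(x)=0.$$
Both $\Delta$ and $\varphi^*\Lambda$ are invariant under $\symgp_3$. All components of $\widetilde S$ therefore make the same contribution to $\Delta\cdot\varphi^*\Lambda$, and this contribution is zero. Since $\varphi^*\Lambda$ is ample, the Hodge index theorem applies to each component and gives $\Delta^2\le0$. Thus
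$$\langle f,h\rangle\le\tfrac14\bigl(\|f\|^2+\|h\|^2\bigr).$$
The result follows on scaling $f$ and $h$ to unit length and choosing the sign of $f$. \qed

\section{The proof of Theorem~\ref{T3}}\label{sT3}

The argument of this section is a special case of that of~\cite{Ka}, and is short enough to give in full. Let $Q_i=I-P_i$.

\begin{lemma}\label{LQ}
For $f\in\RR^X$ and $1\le i\le r-2$,
$$\langle Q_if,Q_{i+1}f\rangle\ge-\tfrac12\|Q_if\|\,\|Q_{i+1}f\|.$$
\end{lemma}
\proof Let $F$ be the space of functions fixed by both $P_i$ and $P_{i+1}$. Let $u$ and $v$ be orthogonal to $F$, with $P_iu=u$ and $P_{i+1}v=v$. The group $\langle K_i,K_{i+1}\rangle$ is generated by the image $G$ of~(\ref{ecable}) and by the $y_j$ with $j\ne i,i+1,i+2$. These $y_j$ commute with $G$ and preserve $u$ and $v$. So $P(G)u$ and $P(G)v$ lie in $F$, and are therefore zero. Applying Proposition~\ref{Pthree} on each orbit of $G$, and then the Cauchy--Schwarz inequality, we get
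\begin{equation}\label{eangle}
|\langle u,v\rangle|\le\tfrac12\|u\|\,\|v\|.
\end{equation}

By Jordan's lemma on two orthogonal projections, $\RR^X$ is an orthogonal sum of minimal subspaces invariant under $P_i$ and $P_{i+1}$, each of dimension one or two. A summand of dimension one makes a nonnegative contribution to $\langle Q_if,Q_{i+1}f\rangle$. A summand of dimension two is orthogonal to $F$, and $P_i$ and $P_{i+1}$ project it onto two lines. By~(\ref{eangle}), the angle between these lines has cosine at most $1/2$. The operators $Q_i$ and $Q_{i+1}$ project it onto the perpendicular lines, which make the same angle. The inequality therefore holds in each summand, and the Cauchy--Schwarz inequality gives it for their sum. \qed

Let $Q=Q_1+\cdots+Q_{r-1}$ and $a_i=\|Q_if\|$. For $|i-j|\ge2$ the projections $Q_i$ and $Q_j$ commute, so $\langle Q_if,Q_jf\rangle\ge0$. The adjacency matrix of a path on $r-1$ vertices has largest eigenvalue $2\cos(\pi/r)$. Lemma~\ref{LQ} therefore gives, for every $f$,
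$$\|Qf\|^2\ \ge\ \sum_{i=1}^{r-1}a_i^2-\sum_{i=1}^{r-2}a_ia_{i+1}
\ \ge\ \Bigl(1-\cos\frac\pi r\Bigr)\sum_{i=1}^{r-1}a_i^2
\ =\ \Bigl(1-\cos\frac\pi r\Bigr)\langle f,Qf\rangle.$$
So every nonzero eigenvalue of the positive semidefinite operator $Q$ is at least $1-\cos(\pi/r)$. Its kernel consists of the constants, because the $K_i$ generate $\brgp_r$. This proves the inequality.

For sharpness, let $\brgp_r$ act on $X=\{1,\ldots,r\}$ by permuting the strands. Then $2Q$ is the Laplacian of a path on $r$ vertices, whose least nonzero eigenvalue is $2-2\cos(\pi/r)$. \qed

\section{The proof of Theorem~\ref{T2}}\label{sT2}

Let $X$ be the orbit in the statement of the theorem, and put $N=n^{4k}$. Note that at most $n^k$ permutations move $k$ or fewer symbols.

\begin{lemma}\label{Lsmall}
Every orbit of $A_i$ on $X$ has at most $N$ elements.
\end{lemma}
\proof Fix $x\in X$. Let $\Omega$ be the union of the cycles of $\pi_{i-1}$ that contain a symbol moved by $t_i$ or $t_{i+1}$. There are at most $2k$ such cycles. The set $\Omega$ is invariant under $\langle\pi_{i-1},t_i,t_{i+1}\rangle$, and the action of $A_i$ does not change this group. By Lemma~\ref{Ly}, an element of $A_i$ replaces $t_i,t_{i+1}$ by permutations $t'_i,t'_{i+1}$ supported in $\Omega$, and conjugates the earlier entries by a permutation $\rho$ supported in $\Omega$.

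There are at most $n^{2k}$ choices for $(t'_i,t'_{i+1})$. Since $\pi_{i+1}$ is unchanged, each choice determines $\rho\pi_{i-1}\rho^{-1}$. Then $\rho$ is determined by the image of one symbol from each cycle in $\Omega$, which leaves at most $n^{2k}$ choices. \qed

For a braid $w$ let $\cE(w)=\sum_x(f(xw)-f(x))^2$. Suppose that $G$ is generated by $w_1,\ldots,w_m$ and has orbits of size at most $N$. Two points of an orbit $O$ are joined by a simple path of fewer than $N$ moves $w_j^{\pm1}$, so
$$(f(x)-f(x'))^2\le N\sum_j\sum_{z\in O}(f(zw_j)-f(z))^2\qquad(x,x'\in O).$$
Sum over $x,x'\in O$, divide by $2|O|$, and sum over $O$. This gives
$$\|f-P(G)f\|^2\le\tfrac12N^2\sum_j\cE(w_j).$$
Each $y_j$ lies in some $A_i$, so by Lemma~\ref{Lsmall} this bound applies to every factor in~(\ref{eP}). Those factors are commuting projections, and hence
$$\|f-P_if\|^2\le\tfrac12N^2\Bigl(\cE(s_i)+\sum_{j=1}^r\cE(y_j)\Bigr).$$

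Let $\cE=\cE(y_1)+\cE(s_1)+\cdots+\cE(s_{r-1})$. The braid $y_j$ is a word of length $2j-1$ in $y_1,s_1,\ldots,s_{r-1}$, with no letter used more than twice. So $\cE(y_j)\le2(2j-1)\cE$, and $\sum_j\cE(y_j)\le2r^2\cE$. If $f$ has sum zero, Theorem~\ref{T3} now gives
$$\frac{4}{r^2}\|f\|^2\le\sum_{i=1}^{r-1}\|f-P_if\|^2\le N^2r^3\cE.$$
The Dirichlet form of the Hurwitz walk is $\cE/4r$, so its spectral gap is at least $r^{-6}N^{-2}$.

Finally, $\pi_r$ is constant on $X$, so a tuple in $X$ is determined by $t_1,\ldots,t_r$, and $|X|\le n^{kr}$. A lazy symmetric walk with gap $\gamma$ is within distance $|X|^{1/2}e^{-\gamma m}$ of uniform after $m$ steps. The second statement follows. \qed

\section{Primitive factorizations}\label{sprim}

From now on the $t_i$ are transpositions, and $n\ge2$. Two tuples are {\em equivalent} if they are related by $\brgp_r$ and simultaneous conjugation. Every element of $\cT_g(\alpha,\beta)$ comes from a covering, and coverings that lie in a connected family give equivalent tuples.

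A {\em colouring} of $x$ modulo $d$ is a map $\chi\colon\{1,\ldots,n\}\to\ZZ/d$ such that
$$\chi\circ\sigma=\chi+1,\qquad\chi\circ t_i=\chi\quad(1\le i\le r).$$
It remains a colouring when an element of $\brgp_r$ is applied to $x$. If $x$ is transitive, a colouring is unique up to an additive constant. We call $x$ {\em primitive} if it has no colouring modulo any $d\ge2$.

The next result is a form of the connectedness theorem for coverings with two special fibres (see Wajnryb~\cite{W}). We include a proof of the version that we need.

\begin{proposition}\label{Pconn}
All elements of $\cT_0(\alpha,\beta)$ are equivalent. For $g\ge1$, all primitive elements of $\cT_g(\alpha,\beta)$ are equivalent.
\end{proposition}
\proof {\bf Genus zero.} The coverings are the functions $a\prod_i(z-p_i)^{\alpha_i}\prod_j(z-q_j)^{-\beta_j}$, where $a\ne0$, the $p_i$ and $q_j$ are distinct, and there are $r$ distinct critical values in $\CC^*$. The parameters range over a Zariski open subset of an affine space, which is connected.

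\medskip\noindent{\bf The torus with $\alpha=\beta=(n)$.}
The zero and the pole differ by a torsion point of order $n/e$, for a divisor $e<n$ of $n$. An elliptic curve with a point of this order is isomorphic to $\CC/(\ZZ+\tau\ZZ)$ with the point $e/n$, and the function is then determined up to a scalar. The requirement of two distinct critical values in $\CC^*$ removes an analytic subset of the parameters. So there is at most one equivalence class for each $e$.

Take $\ZZ/n$ as the set of symbols, and let $c(a)=a+1$. The transposition $(a,a+e)$ is said to have {\em difference} $e$, which is defined up to sign. If $u$ has difference $e$, then the largest modulus for which $(c;u,u)$ has a colouring is $\gcd(e,n)$. The proper divisors $e$ of $n$ thus give inequivalent triples. It follows that every class contains a triple $(c;u,u)$, and that the class of such a triple is determined by $\gcd(e,n)$.

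\medskip\noindent{\bf Reduction of the general case.}
Call two equal adjacent transpositions a {\em pair}. The moves
$$(u,u,t)\mapsto(u,utu,u)\mapsto(t,u,u)$$
show that a pair can be put in any position without changing any entry.

Suppose that $t_i$ is a cut and $t_{i+1}$ is a join. There are three cases, in each of which we apply an element of $A_i$.

i) The join involves neither of the two cycles produced by the cut. Then $s_i$ interchanges $t_i$ and $t_{i+1}$, and the join comes first.

ii) The join involves exactly one of them. On the orbit concerned, $(\pi_{i-1};t_i,t_{i+1})$ has genus zero, with two cycles at each end. There is a triple with the same cycle types in which the join comes first. By the genus zero case, an element of $A_i$ makes the join come first.

iii) The join involves both. On the orbit concerned, the triple has genus one, with one cycle at each end. By the torus case, an element of $A_i$ turns $t_i,t_{i+1}$ into a pair. Its two symbols lie on one cycle of $\pi_{i-1}$, so the other entries still generate a transitive group. We move the pair to the right-hand end, and continue with the other entries.

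The first two cases reduce the number of occurrences of a cut before a join, and the third shortens the tuple. We therefore arrive at
$$(x_0,u_1,u_1,\ldots,u_m,u_m),$$
where $x_0$ is transitive and has all of its joins before its cuts. The partial product $c$ between the joins and the cuts has the same orbits as the group generated by $x_0$. Thus $c$ is an $n$-cycle, $x_0\in\cT_0(\alpha,\beta)$, and $m=g$.

\medskip\noindent{\bf Normalizing the pairs.}
For any entry $t$, including $\sigma$, two moves change $(t,u,u)$ into $(tut^{-1},tut^{-1},t)$. Two more return the pair to the right of $t$, and the whole braid lies in $\brgp_r$. So a pair may be conjugated by any element of the group generated by the other entries, with those entries unchanged.

Number the symbols so that $c(a)=a+1$. Let $e_j$ be the difference of $u_j$, and let $\delta$ be the greatest common divisor of $n$ and the differences of the transpositions in $x_0$. Then $\delta$ is the largest modulus for which $x_0$ has a colouring, and primitivity says that $\gcd(\delta,e_1,\ldots,e_g)=1$. The group generated by $x_0$ contains $c$, and so contains every transposition whose difference is divisible by $\delta$. Hence we may replace $u_j$ by any transposition whose difference is congruent to $\pm e_j$ modulo $\delta$. By conjugating with a translate of $u_l$, for $l\ne j$, we may also replace $e_j$ by $e_j-e_l$ when this is nonzero.

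Euclid's algorithm now makes $e_1$ a unit modulo $\delta$. Every such unit lifts to a unit modulo $n$, so we may assume that $\gcd(e_1,n)=1$. Place the first pair between the joins and the cuts of $x_0$. By the torus case, an element of the corresponding $A_i$ makes $e_1=1$. This conjugates $\sigma$ and the joins, but does not change $c$. Return the pair to its place.

By the genus zero case, we can now carry $x_0$ to one fixed tuple whose joins precede its cuts. Number the symbols by the $n$-cycle of that tuple. The colouring of $x_0$ modulo $\delta$ is carried along, so $u_1$ still has difference $\pm1$ modulo $\delta$, and we may make $u_1=(0,1)$. Then $x_0$ and $u_1$ generate $\symgp_n$, so we may make every $u_j$ equal to $(0,1)$. The resulting tuple does not depend on the one with which we started. \qed

\section{A random walk on cut-and-join diagrams}\label{sdiag}

Let $r\ge1$. A {\em diagram} of type $(g,\alpha,\beta)$ is a connected directed graph with positive integer weights on its edges, and with the following structure.
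\begin{enumerate}
\item For each part of $\alpha$ there is a labelled source, and for each part of $\beta$ a labelled sink. Each is incident with one edge, whose weight is that part.
\item There are inner vertices $1,\ldots,r$. Each is a {\em join}, with two incoming edges and one outgoing edge, or a {\em cut}, with one incoming edge and two outgoing edges. Its incoming and outgoing weights have equal sums.
\item Edges between inner vertices are directed from the smaller vertex to the larger.
\item At each inner vertex, the two edges on the same side are given an order.
\end{enumerate}
Let $w(D)$ be the product of the weights of the edges of $D$ between inner vertices, and put
$$Z_g(\alpha,\beta)=\sum_Dw(D),\qquad\nu(D)=w(D)/Z_g(\alpha,\beta).$$
The group $\Gamma=\Aut\alpha\times\Aut\beta\times(\ZZ/2)^r$ acts on diagrams by changing the labels and the orders, and it preserves $\nu$.

A tuple $x\in\cT_g(\alpha,\beta)$ gives a diagram whose edges are the cycles of $\pi_0,\ldots,\pi_r$, weighted by length. Vertex $i$ records the effect of $t_i$, and a cycle that $t_i$ does not touch continues as the same edge. There are $|\Gamma|$ ways to choose the labels and orders, and a tuple together with such a choice is called {\em decorated}. The following count is due to Cavalieri, Johnson and Markwig~\cite{CJM}.

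\begin{lemma}\label{Lcount}
Each diagram $D$ arises from exactly $n!\,w(D)$ decorated tuples. Hence $H_g(\alpha,\beta)=Z_g(\alpha,\beta)/|\Gamma|$.
\end{lemma}
\proof There are $n!/\prod_j\alpha_j$ choices for $\sigma$ with its cycles labelled. Given cycles of lengths $a$ and $b$ can be joined in $ab$ ways. A cycle of length $a+b$ can be cut into an ordered pair of cycles of lengths $a$ and $b$ in $a+b$ ways. So each inner vertex contributes the product of its incoming weights, and the weights at the sources cancel $\prod_j\alpha_j$. A tuple is transitive exactly when its graph is connected. \qed

Theorem~\ref{T3} concerns a single orbit, whereas $\cT_g(\alpha,\beta)$ may contain many. The next lemma shows that, as far as diagrams are concerned, the primitive tuples are enough. Let $L=1+\log_2n$.

\begin{lemma}\label{Lprim}
If $g\ge1$, then at least a fraction $1/L$ of the decorated tuples giving any one diagram are primitive.
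\end{lemma}
\proof By~(\ref{er}), the diagram has cycle rank $g$, so some edge lies on a circuit. Suppose that this edge leaves vertex $j$ and has weight $m$. In a decorated tuple $x$ it corresponds to a cycle $c$ of $\pi_j$, which we regard as a permutation fixing all other symbols. For $a\in\ZZ/m$, obtain $x^{(a)}$ from $x$ by conjugating $t_{j+1},\ldots,t_r$ by $c^a$ and carrying the decoration along. Since $c$ commutes with $\pi_j$ and preserves each of its cycles, this is an action of $\ZZ/m$ on the decorated tuples giving the diagram.

A colouring increases by one at each step along $c$, so a prime $p$ for which $x^{(a)}$ has a colouring must divide $m$. We claim that, for each such $p$, the values of $a$ for which there is a colouring modulo $p$ lie in a single residue class modulo $p$. It suffices to show that $p$ divides $a$ if $x$ and $x^{(a)}$ have colourings $\chi$ and $\chi'$ modulo $p$.

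The function $\psi_1=\chi'-\chi$ is invariant under $\sigma,t_1,\ldots,t_j$. It therefore takes a single value on the three cycles at any inner vertex $i\le j$. Similarly, $\psi_2=\chi'\circ c^a-\chi$ is invariant under $\pi_j,t_{j+1},\ldots,t_r$, and takes a single value at any inner vertex $i>j$. Now $\psi_2=\psi_1+a$ on the symbols of $c$, and $\psi_2=\psi_1$ on all other symbols. So the values at two adjacent inner vertices agree, except across the chosen edge, where they differ by $a$. Going round the circuit gives $a\equiv0\pmod p$, as claimed.

By the Chinese remainder theorem, the proportion of $a$ for which $x^{(a)}$ is primitive is at least $\prod_{p\mid m}(1-1/p)$. There are at most $\log_2n$ factors, and the $i$-th is at least $i/(i+1)$. The product is therefore at least $1/L$. \qed

We now define the walk, for $r\ge2$. The {\em $i$-th remainder} of a diagram is obtained by erasing the vertices $i$ and $i+1$ and all edges between them. The other edges at these two vertices are left loose, and keep their weights, their directions and their other ends. One step of the {\em diagram walk} chooses $i\in\{1,\ldots,r-1\}$ uniformly. It then chooses a diagram with the same $i$-th remainder as the current one, with probability proportional to $w$.

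\begin{theorem}\label{Twalk}
Start the diagram walk from a uniformly random element of a $\Gamma$-orbit. After $m$ steps, its total variation distance from $\nu$ is at most
$$\sqrt{(r+1)!}\;n^r\exp\Bigl(-\frac{4m}{L^2r^3}\Bigr).$$
\end{theorem}
\proof Let $R_i$ denote conditional expectation, under $\nu$, given the $i$-th remainder. The transition operator is $R=(R_1+\cdots+R_{r-1})/(r-1)$. It is positive semidefinite on $L^2(\nu)$, and each $R_i$ commutes with $\Gamma$.

Let $f$ be a $\Gamma$-invariant function on diagrams. Then $f$ and $R_if$ may be regarded as functions on $\cT_g(\alpha,\beta)$, invariant under conjugation. We claim that $R_if$ is invariant under $K_i$. By Lemma~\ref{Ly}, the braid $y_1\cdots y_j$ conjugates $\pi_0,\ldots,\pi_j$ by $\pi_j$. This preserves every cycle of $\pi_j$, and so does not change the diagram. The braid $s_i$ changes no partial product except $\pi_i$, and preserves the set of symbols moved by $t_i$ or $t_{i+1}$. It therefore does not change the $i$-th remainder. This proves the claim.

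Let $\cO=\cT_0(\alpha,\beta)$ if $g=0$, and let $\cO$ be the set of primitive tuples in $\cT_g(\alpha,\beta)$ if $g\ge1$. Let $\nu'$ be the distribution of the diagram of a uniformly random decorated element of $\cO$. Lemmas~\ref{Lcount} and~\ref{Lprim} give
\begin{equation}\label{ecomp}
\nu/L\le\nu'\le L\nu.
\end{equation}
By Proposition~\ref{Pconn}, conjugation permutes the $\brgp_r$-orbits in $\cO$ transitively. Each of these orbits therefore induces the same distribution $\nu'$. Apply Theorem~\ref{T3} to one of them. Since $P_if$ is the $K_i$-invariant function nearest to $f$, we obtain
$$\frac4{r^2}\Var_{\nu'}(f)\le\sum_{i=1}^{r-1}\|f-R_if\|^2_{L^2(\nu')}.$$
The variance is the least mean square distance to a constant, so~(\ref{ecomp}) may be applied to both sides. This gives
$$\frac{4}{L^2r^2}\Var_\nu(f)\le\sum_{i=1}^{r-1}\|f-R_if\|^2_{L^2(\nu)}=(r-1)\langle f,(I-R)f\rangle_{L^2(\nu)}.$$
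Thus $R$ has spectral gap at least $4/(L^2r^3)$ on $\Gamma$-invariant functions.

The density of the initial distribution with respect to $\nu$ is $\Gamma$-invariant. Its squared norm is at most $Z_g(\alpha,\beta)$, because $w\ge1$. Finally, $|\cT_g(\alpha,\beta)|\le n!\,(n^2/2)^r$, so Lemma~\ref{Lcount} and~(\ref{er}) give
$$Z_g(\alpha,\beta)\le l(\alpha)!\,l(\beta)!\,n^{2r}\le(r+1)!\,n^{2r}.$$
The result follows, since total variation distance is bounded by the $L^2(\nu)$ distance between densities. \qed

Each step of the walk takes time polynomial in $r$ and $\log n$. Indeed, a remainder has six, four or two loose edges. In the first two cases there is a bounded number of ways to attach them to the vertices $i$ and $i+1$, and the weight of a new edge is determined by the other weights. These possibilities can be listed and tested. In the third case, an edge of some weight $m$ is cut into weights $a$ and $m-a$, which are then rejoined. We must choose $a$ with probability proportional to $a(m-a)$. This can be done by binary search, since the partial sums are given by a cubic polynomial. The rational probabilities involved can be simulated by random bits with exponentially small error.

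For an initial diagram, join all the sources into one edge of weight $n$, cut and rejoin that edge $g$ times, and then cut it into the parts of $\beta$. Apply a random element of $\Gamma$. Theorem~\ref{Twalk} then shows that we can sample from $\nu$, within distance $\eta$, in time polynomial in $r$, $\log n$ and $\log\eta^{-1}$.

\section{The proof of Theorem~\ref{T1}}\label{sT1}

The right-hand side of~(\ref{eone}) can be evaluated exactly in time polynomial in $r$ and $\log n$. By symmetry we may therefore assume that $l(\alpha)\ge2$ and $l(\beta)\ge2$, so that $2\le l(\beta)\le r$. We shall merge the parts of $\beta$ one at a time.

For $a<b$, let $\beta^{ab}$ be obtained from $\beta$ by replacing $\beta_a$ and $\beta_b$ by their sum. Let $p_{ab}$ be the probability, under $\nu$, that vertex $r$ is a cut whose outgoing edges end at the sinks $a$ and $b$.

\begin{lemma}\label{Lratio}
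We have
$$p_{ab}\,Z_g(\alpha,\beta)=2(\beta_a+\beta_b)\,Z_g(\alpha,\beta^{ab}),$$
and $p_{ab}\ge r^{-3}$ for some $a<b$.
\end{lemma}
\proof Replace vertex $r$ and the sinks $a$ and $b$ by a single sink. This gives each diagram of type $(g,\alpha,\beta^{ab})$ twice, once for each order at vertex $r$. The edge entering vertex $r$ comes from an inner vertex, since the diagram is connected and $r\ge2$. So $w$ is divided by $\beta_a+\beta_b$, and the identity follows.

The sum of the $p_{ab}$ is the probability that $t_r$ is a cut in a uniformly random $x\in\cT_g(\alpha,\beta)$. Equivalently, it is the probability that the symbols of $t_r$ lie on different cycles of $\pi_r$. The braid $s_js_{j+1}\cdots s_{r-1}$ permutes $\cT_g(\alpha,\beta)$, preserves $\pi_r$, and carries $t_j$ unchanged to the last position. So this probability is the same for every $t_j$. The group $\langle\pi_r,t_1,\ldots,t_r\rangle$ is transitive and $l(\beta)\ge2$, so in every tuple some $t_j$ has its symbols on different cycles of $\pi_r$. Hence $\sum_{a<b}p_{ab}\ge1/r$, and this sum has at most $r^2$ terms. \qed

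Let $\eta=\varepsilon/(8r^4)$. Take independent samples, each within distance $\eta/2$ of $\nu$, and let $\hat p_{ab}$ be the observed frequencies of the above events. Select $a<b$ for which $\hat p_{ab}$ is largest, record the factor $2(\beta_a+\beta_b)/\hat p_{ab}$, and replace $\beta$ by $\beta^{ab}$. Repeat until $\beta=(n)$. There are fewer than $r$ stages, and Lemma~\ref{Lratio} holds at each of them with the original value of $r$ in its lower bound.

By Hoeffding's inequality, $O(\eta^{-2}\log r)$ samples per stage ensure that, with probability at least $3/4$, all frequencies at all stages satisfy $|\hat p_{ab}-p_{ab}|\le\eta$. In that event each selected $p_{ab}$ is at least $r^{-3}-2\eta\ge r^{-3}/2$, so
$$\left|\frac{\hat p_{ab}}{p_{ab}}-1\right|\le2\eta r^3=\frac{\varepsilon}{4r}.$$
By Lemma~\ref{Lratio}, the product of the recorded factors is then within a factor $1\pm\varepsilon$ of $Z_g(\alpha,\beta)/Z_g(\alpha,(n))$. We know $Z_g(\alpha,(n))$ exactly from~(\ref{eone}) and Lemma~\ref{Lcount}. Multiplying by it, and dividing by $2^r|\Aut\alpha|\,|\Aut\beta|$, gives the required estimate of $H_g(\alpha,\beta)$. The total time is polynomial in $r$, $\log n$ and $1/\varepsilon$. \qed

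\section{Computational comments}\label{scom}

The method generates coverings as well as counting them. After sampling a diagram, make each choice in the proof of Lemma~\ref{Lcount} uniformly at random. This produces an element of $\cT_g(\alpha,\beta)$ within distance $\varepsilon$ of uniform, in time polynomial in $n$, $g$ and $\log\varepsilon^{-1}$. If $g=0$, or if the parts of $\alpha$ and $\beta$ have no common factor, then $\nu'=\nu$ in the proof of Theorem~\ref{Twalk}, and $L$ may be replaced by $1$.

Connectedness is essential in Theorem~\ref{T1}. Suppose that transitivity is not required, and take $\beta=(n/2,n/2)$ with $l(\alpha)-2$ transpositions. All of these must be joins, so a factorization exists exactly when the parts of $\alpha$ can be divided into two sets with equal sums. For parts given in binary this question is NP-complete. The analogue of Theorem~\ref{T1} for disconnected coverings is therefore false unless ${\rm NP}={\rm RP}$.

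We have not extended Theorem~\ref{T1} to three or more arbitrary ramification types. Theorem~\ref{T3} still holds there, but Lemma~\ref{Lsmall} no longer gives a polynomial bound, and we do not know how to average over an orbit of $A_i$ efficiently. We have also made no attempt to optimize the exponents in Theorem~\ref{T2}.

\end{document}
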